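\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pf}{\operatorname{Pf}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{\textbf{Shifted Symplectic Residues\\ and Calabi--Yau Fivefolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an integration theory for $(-3)$-shifted symplectic derived schemes, and hence a Donaldson--Thomas theory for stable sheaves on Calabi--Yau fivefolds. Every such scheme has a square root of its virtual canonical bundle. The cohomology of this line bundle has a Batalin--Vilkovisky deformation, whose generic fibre is periodic Borel--Moore homology. For a projective family, with arbitrary obstructions and arbitrary fibre dimension, we define an integral on this deformation which commutes with base change. It weights a spherical sheaf by a Pfaffian divided by a determinant, and its values are regular functions on the base. As an application, we attach to every isolated sheaf a multiplicity which bounds from below the number of sheaves into which it deforms. We also prove that no theory of this kind exists for shifts $n\leq -4$.
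\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Pantev, To\"en, Vaqui\'e and Vezzosi proved in \cite{ptvv} that derived moduli of sheaves on a Calabi--Yau variety of dimension $d$ are $(2-d)$-shifted symplectic. They suggested that this should lead to an extension of Donaldson--Thomas theory \cite{th} to dimensions $d>3$. For $d=4$ the extension now exists \cite{bj,ot}. This article deals with all the remaining dimensions: we construct a theory for the shift $-3$, and show that no lower shift admits one.

In dimension five the weight of a rigid sheaf is no longer a sign, and deformation invariance is replaced by \emph{regularity}. The weights have poles where sheaves collide, but their sum has none. Call a sheaf $E$ \emph{spherical} if its trace-free groups $\mathrm{Ext}^{*}(E,E)_{0}$ vanish.

\begin{thm}\label{ti0}
Let $X\to S=\Spec R$ be a smooth projective family of Calabi--Yau fivefolds over a reduced base. Let $M\to S$ be a projective derived moduli scheme of stable sheaves of positive rank and fixed determinant. The virtual canonical bundle has a square root $K^{1/2}$, with a trivialization $\tau_E$ at each spherical sheaf $E$. The complex $\mathbb{R}\Gamma(M,K^{1/2})$ has a one-parameter deformation $\BV(M)$ with the following properties.
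\begin{enumerate}
\item There are $R$-linear maps $\int_M:H^{n}(\BV(M))\to R$ commuting with base change.
\item If the fibres of $M$ have dimension at most $n+1$, then $H^{n}(\BV(M))=H^{n}(M,K^{1/2})$.
\item If all sheaves in a fibre $M_s$ are spherical, then for $\varphi\in H^0(\BV(M))$
$$\Big(\int_M\varphi\Big)(s)=\sum_{E\in M_s}\tau_E(\varphi).$$
\end{enumerate}
\end{thm}

\begin{center}\textbf{Integral forms and half-densities}\end{center}

\v{S}evera observed that on an odd symplectic supermanifold, half-densities are the cohomology of multiplication by the symplectic form $\omega$, and that the de Rham differential then induces the Batalin--Vilkovisky operator \cite{se}. On a derived scheme, $\omega$ is only non-degenerate up to homotopy, and this recipe depends on how one totalizes an infinite double complex.

For the shift $-3$ the difficulty comes only from the forms $dy$, where $y$ is a coordinate of degree $-1$. We replace polynomials in $dy$ by their local cohomology, that is, by strictly negative powers of $dy$. This gives a filtered complex $N$ of \emph{integral forms}, which computes Borel--Moore homology. On $N$ the double complex is finite along each diagonal, and \v{S}evera's recipe becomes homotopy invariant. Since $\omega$ is exact once the Hodge filtration is forgotten, a gauge transformation brings us back to Borel--Moore homology, where we can take the degree. The construction is global, and needs neither a gluing of Darboux charts nor an orientation.

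\begin{center}\textbf{Existence results}\end{center}

The \emph{parity} of $M$ at a point $x$ is $\epsilon=\dim H^{0}(\LL_x)-\dim H^{-1}(\LL_x)$ modulo $2$. We will see that it is locally constant when $M$ is $(-3)$-shifted symplectic. Our main result is the following.

\begin{thm}\label{ti1}
Let $M$ be a quasi-projective $(-3)$-shifted symplectic derived scheme over $S$. There are a line bundle $K^{1/2}$ on $M$ and a bounded above complex $\BV(M)$ of $R[u]$-modules, with $u$ of degree $-2$, such that:
\begin{enumerate}
\item $(K^{1/2})^{\otimes 2}\simeq\det\LL$ on the truncation of $M$, and $\BV(M)/u\simeq\mathbb{R}\Gamma(M,K^{1/2})$.
\item If $M$ is projective, there are $R$-linear maps $\int_M:H^{n}(\BV(M))\to R$ with $\int_M u\varphi=\int_M\varphi$. They are additive on disjoint unions. For $M=S$ and $n=0$ the integral is the identity of $R$.
\item These data commute with base change. Up to isomorphism, they do not depend on the choices made in their construction.
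\item If $R=\CC$ and $M$ has parity $\epsilon$, then
$$H^{n}(\BV(M)[u^{-1}])\simeq\bigoplus_{m\equiv n+\epsilon\ (2)}H^{BM}_{m}(M(\CC),\CC).$$
\end{enumerate}
\end{thm}

The integral is explicit in local models. These are given by functions $s_1,\dots,s_b$ of $a$ variables and a skew matrix $B$ with $Bs=0$. At an isolated zero, with $b-a$ even and $s_1,\dots,s_a$ a system of parameters, we find (Theorem \ref{tcrit})
\begin{equation}\label{eres}
\int f=\pm\operatorname{Res}\left[\frac{f\cdot\Pf\,(B_{ij})_{i,j>a}\;dx_1\cdots dx_a}{s_1\cdots s_a}\right].
\end{equation}

One cannot ask for locally constant values. Take $a=0$ and $b=2$. For $s=0$ and $B_{12}\neq0$ the model is a point, and for $s\neq0$ and $B=0$ it is empty. Both specialize to $s=B=0$, so the weight of the point must tend to zero with $B_{12}$.

For lower shifts even regularity is impossible. By a \emph{residue theory} we mean any rule which gives each finite family of $n$-shifted symplectic schemes a line bundle and a linear form on its sections, compatibly with passage to fibres (Definition \ref{dres}).

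\begin{thm}\label{ti2}
Let $n\leq0$. There is a residue theory in shift $n$ which is non-zero on the point if and only if $n\geq-3$.
\end{thm}

\begin{center}\textbf{Examples and applications}\end{center}

The rank of the residue pairing is a multiplicity $\mu(E)$, defined for every isolated stable sheaf on a Calabi--Yau fivefold. We show that $E$ deforms to at least $\mu(E)$ sheaves, counted with length, on every nearby fivefold (Corollary \ref{cmult}). This criterion does not require $\mathrm{Ext}^2$ to be small. Indeed, every Artinian Gorenstein algebra of embedding dimension three underlies a $(-3)$-shifted symplectic point whose multiplicity equals its length. On shifted cotangent bundles the integral recovers the usual virtual degree. Finally, integral forms give a trace map on moduli of sheaves on any threefold, and of ideal sheaves on any fourfold (Proposition \ref{pamp}).

\begin{center}\textbf{Future works and open questions}\end{center}

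What we construct is a linear form, and a number is obtained only after choosing an integrand. We do not construct a preferred integrand on a general moduli space of sheaves. We expect this problem to be related to anomaly cancellation in holomorphic Chern--Simons theory \cite{coli}. We also leave open the case of strictly semistable sheaves, and functoriality for Lagrangian correspondences.

\begin{center}\textbf{Related works}\end{center}

The closest works are those of Pridham. In \cite{p1} he quantizes square roots of the canonical bundle for the shift $-1$, and relates them to the vanishing cycles of \cite{bbdjs}. In \cite{p2} he obtains Borel--Moore classes from quantizations for the shift $-2$, using right de Rham complexes. Proposition \ref{pamp} is close to that construction. The use of a parameter of non-zero degree for negative shifts is proposed in \cite{ptvv,cptvv}.

The twist by $\omega$ is \v{S}evera's idea \cite{se}, following Khudaverdian \cite{kh}. Integral forms on supermanifolds are due to Bernstein and Leites \cite{bl}. For $B=0$ and $a=b$ our integral is Grothendieck's trace, studied for non-isolated zeros by Chang and Li \cite{chli}. Residue theorems for Pfaffian-weighted sums occur, in another setting, in \cite{bw}. Square roots of determinant lines on odd-dimensional Calabi--Yau varieties are studied in \cite{no,cl}.

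Enumerative work on fivefolds has so far concerned curves and membranes \cite{no,gps}. To our knowledge, no integration theory for $(-3)$-shifted symplectic schemes was available. Theorem \ref{ti2} has a physical analogue: holomorphic Chern--Simons theory on a fivefold is a twist of super Yang--Mills theory in its maximal dimension, ten \cite{ba}.

\bigskip
\noindent\textbf{Notations and conventions.}
\begin{itemize}
\item Base rings $R$ are reduced and finitely generated over $\CC$, and $S=\Spec R$. Degrees are cohomological.
\item Derived schemes $M$ are locally of finite presentation over $S$ and admit an immersion into a projective space over $S$. We write $h^0(M)$ for the truncation and $\LL$ for the cotangent complex over $S$.
\item De Rham algebras are graded by total degree, with differential $D=\delta+d$, where $\delta$ is the internal differential. Thus a $(-3)$-shifted symplectic form is a cocycle of degree $-1$ in the second step $F^2$ of the completed Hodge filtration.
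\item The symbol $\pm$ denotes a sign depending only on ranks and degrees.
\end{itemize}

\section{Definitions and properties}

In this section $M$ is any derived scheme over $S$. We define its complex of integral forms, and show that it does not depend on the model used for $M$.

\subsection{Presentations and de Rham algebras}

\begin{df}
A \emph{presentation} of $M$ consists of an open subscheme $U$ of a smooth projective $S$-scheme, a quasi-coherent sheaf $A$ of commutative dg-algebras on $U$, and an equivalence $M\simeq\Spec A$. We require $A^0=\OO_U$, and that $A$ is locally free as a graded algebra, on finitely many generators in each negative degree. A \emph{refinement} is a presentation $(U',A')$ with a compatible smooth map $p:U'\to U$, such that $A'$ is obtained from $p^*A$ by adjoining free generators.
\end{df}

Locally we write $x_1,\dots,x_a$ for \'etale coordinates on $U$ over $S$, and $y_1,\dots,y_b$ for the generators of degree $-1$. We put $s_j=\delta y_j$. The letter $z$ stands for any generator of degree $|z|\leq-2$.

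\begin{lem}\label{lpres}
Presentations exist, and any two have a common refinement.
\end{lem}
\textbf{Proof.} Start from a closed immersion $i:M\to U$ and a map $A\to i_*\OO_M$. For existence take $A=\OO_U$. For a common refinement take $A=A_1\boxtimes A_2$ on $U_1\times_SU_2$. Suppose that the homotopy fibre $C$ of this map has cohomology in degrees $\leq-m$, with $m\geq0$.

Cover $U$ by affine opens $U_f$, for sections $f$ of an ample line bundle. Sections and hypercohomology classes on $U_f$ extend to $U$ after multiplication by a power of $f$, and two extensions agree after a further multiplication. Apply this to generators of the coherent sheaf $H^{-m}(C)$. We get a sum $W$ of line bundles and a map $W[m]\to C$, surjective on $H^{-m}$, whose composite to $A$ is represented by a map of complexes. Adjoin $W$ to $A$ in degree $-m-1$ with this differential. The new fibre lies in degrees $\leq-m-1$, and we iterate. \hfill$\Box$\\

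Fix a presentation. By Jouanolou's lemma \cite{jo} there is a torsor $q:J\to U$ under a vector bundle with $J$ affine. Let $\Omega$ be the de Rham algebra of $\Gamma(J,q^*A)$ over $R$, totalized by direct sums, and let $\Omega_J$ be that of $\OO(J)$. Let $F^w\Omega$ be the $w$-th power of the ideal generated by $q^*\Omega^1_{A}$. We call $w$ the \emph{weight}; forms along the fibres of $q$ have weight zero. Then
$$\gr^w\Omega=\Gamma\big(J,\Omega^\bullet_{J/U}\otimes q^*\Sym^w_A(\Omega^1_A[-1])\big)\simeq\mathbb{R}\Gamma(M,\wedge^w\LL)[-w],$$
by the Poincar\'e lemma along $q$. So the completion $\widehat\Omega$ computes the closed forms of \cite{ptvv}.

Locally $\Omega$ is free over $\Omega_J$ on the elements $y,z,Dy,Dz$. Killing $A^{<0}$ and $D(A^{<0})$ thus defines a map of dg-algebras
$$\rho:\Omega\to\Omega_J,\qquad\rho(dy_j)=-s_j .$$

\begin{lem}\label{lrho}
For every $g\in\Omega$ of degree $0$, the map $\rho:\Omega[g^{-1}]\to\Omega_J[\rho(g)^{-1}]$ is a quasi-isomorphism. Moreover $H^i(\widehat\Omega)=0$ for $i<0$.
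\end{lem}
\textbf{Proof.} The powers of the ideal generated by $\Omega^1_J$ form a finite filtration, with graded pieces $\Omega^k_J\otimes\overline\Omega$, where $\overline\Omega=\Omega/(\Omega^1_J)$. Now $\overline\Omega$ is a complex of finite modules over its degree zero part, which is locally $\OO_J[dy]$. Locally it is the tensor product of the contractible algebra on the pairs $(z,Dz)$ and of the Koszul complex of the regular sequence $Dy_j=s_j+dy_j$. Hence it is a resolution of $\OO(J)$. Inverting $g$ is a flat base change. So is the completion, which in each degree is the $(dy)$-adic one. Both claims follow. \hfill$\Box$

\subsection{Integral forms}

A \emph{filtered module} is a dg-module $K$ over $\Omega$ with a compatible exhaustive decreasing filtration indexed by $\mathbb{Z}$. Its completion $\widehat K$ is a module over $\widehat\Omega$. A map of filtered modules is an \emph{equivalence} if it is a quasi-isomorphism on graded pieces. It then induces quasi-isomorphisms on each $F^w\widehat K$ and on $\widehat K$.

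Let $V=\Gamma(J,q^*A^{-1})$. Since $V$ is projective, there is an $\OO(J)$-linear map $\nu$ from $V$ to the degree zero part of $F^1\Omega$ with $\nu(y)\equiv dy$ modulo $(\Omega^1_J)$. For a direct summand $W\subset V$ of rank $c$, with generators $w_i$, form the \v{C}ech complex
$$\Gamma_W\Omega=\bigotimes_i\big(\Omega\to\Omega[\nu(w_i)^{-1}]\big),$$
where $\nu(w_i)^{-1}$ has weight $-1$.

Locally $\Omega$ is a polynomial algebra in the elements $\nu(y_j)$, of weight one, over the algebra on the remaining generators. So the \v{C}ech differential has cohomology only in degree $c$, both before and after taking graded pieces. Truncation therefore connects $\Gamma_W\Omega$ to the local cohomology $H^c_W(\Omega)[-c]$ by maps which are both equivalences and quasi-isomorphisms. We pass freely between these two models. Changing $\nu$ only adds nilpotent elements of $F^1$, and does not change the local cohomology.

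\begin{df}
The filtered module of \emph{integral forms} is
$$N=H^b_V(\Omega)[2a-b]\simeq\Gamma_V\Omega[2a].$$
\end{df}

Locally $N$ is free, over $q^*A$ and the forms along $q$, on the monomials
$$m=dx_I\cdot dy^{-\alpha}\cdot dz_1\cdots dz_l,\qquad\alpha_1,\dots,\alpha_b\geq1,$$
where repetitions among the $z_i$ are allowed. Such a monomial has degree $|I|+b-2a+\sum(|z_i|+1)$ and weight $|I|-|\alpha|+l$. We call \emph{level} the sum of degree and weight.

\begin{lem}\label{lfin}
All monomials have level $\leq0$, and there are finitely many of each level. The complex $N$ is bounded above, and $N=\widehat N$.
\end{lem}
\textbf{Proof.} The level of $m$ is
$$-2(a-|I|)-(|\alpha|-b)+\sum(|z_i|+2).$$
Every term is $\leq0$. A factor $dz$ contributes zero only if $|z|=-2$. It is then odd, and occurs at most once. This proves the first claim. The coefficients have degree at most $\dim(J/U)$. So $N$ is bounded above, and in a fixed degree $F^wN=0$ for large $w$. \hfill$\Box$\\

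By Lemma \ref{lrho}, the map $\rho$ identifies $H^i(N)$ with de Rham cohomology with supports:
$$H^i(N)\simeq H^{i+2a}_{h^0(M)}(U,\Omega^\bullet_{U/S}).$$
For $R=\CC$ this is $H^{BM}_{-i}(M(\CC),\CC)$, see \cite{ha}. If $M$ is projective, it is closed in the given compactification of $U$. Forgetting supports and applying the de Rham trace of the compactification gives
$$\tr:H^0(N)\to R,$$
which commutes with base change.

We also need the linear version of $N$. For a complex $L$ of vector bundles in degrees $\leq0$, with $L^0$ of rank $a$ and $L^{-1}$ of rank $b$, put
$$\Sigma(L)=H^b_{L^{-1}}\big(\Sym(L[-1])\big)[2a-b].$$
We have $\Sigma(L\oplus L')=\Sigma(L)\otimes\Sigma(L')$. Once the forms along $q$ are removed, the fibre of $\gr N$ at a point $x$ of $M$ is $\Sigma(\LL_x)$.

Over a field, an acyclic $L$ is a sum of two-term complexes of three kinds. For each of them $\Sigma(L)$ has one-dimensional cohomology, in degree and weight zero:
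\begin{itemize}
\item[(a)] If $\delta(dy)=dx$, then $\delta(dy^{-k})=-k\,dx\,dy^{-k-1}$, and the cohomology is spanned by $dx/dy$.
\item[(b)] If $\delta(dz)=dy$, then $\Sym(L[-1])$ resolves the field and becomes acyclic on inverting $dy$. So forgetting supports is a quasi-isomorphism.
\item[(c)] If $L$ lies in degrees $\leq-2$, the cohomology is spanned by $1$.
\end{itemize}

\subsection{Change of presentation}

\begin{prop}\label{pind}
Let $(U',A')$ refine $(U,A)$, and let $J'$ map to $J$ over $p$. Then $N$ and $N'$ are connected by a chain of equivalences of filtered $\Omega$-modules, compatible with restriction to open subsets of $U$. If $M$ is projective, the induced isomorphism on $H^0$ preserves $\tr$.
\end{prop}
\textbf{Proof.} Put $r=a'-a$ and $T=q'^{-1}(h^0(M))$. We keep the notation $V$ for its pull-back to $J'$. The relative cotangent complex of $A'$ over $A$ is acyclic. So the map $y\mapsto d_{U'/U}(\delta y)$, from $V'/V$ to $q'^*\Omega^1_{U'/U}$, is surjective along $T$. Split it on $T$, lift the splitting to $V'$ over the affine scheme $J'$, and call its image $W$.

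Replacing $J'$ by a principal open neighbourhood of $T$ changes all our modules by equivalences, because $q'^*A'$ is acyclic outside $T$. We may therefore assume that $W$ has rank $r$, that $V\oplus W$ is a direct summand of $V'$, and that the zero scheme $Z\subset J'$ of $\delta W$ is smooth over $U$. Both $Z\times_Uh^0(M)$ and its closed subscheme $T$ are then smooth over $h^0(M)$, of the same relative dimension. Shrinking again, we may assume that they are equal.

Choose $\nu'$ extending $\nu$. For a local basis $w_i$ of $W$ put $f_i=\nu'(w_i)$ and
$$t=\frac{Df_1\cdots Df_r}{f_1\cdots f_r}\in H^r_W(\Omega').$$
This class is closed and lies in $F^0$. It does not depend on the basis: the determinant of a change of basis cancels, and the terms containing derivatives of its entries are multiples of some $f_i$. We lift $t$ to a cocycle of $F^0\Gamma_W\Omega'$, and obtain
\begin{equation}\label{echain}
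\Gamma_V\Omega\xrightarrow{\ \cdot t\ }\Gamma_{V\oplus W}\Omega'[2r]\longleftarrow\Gamma_{V'}\Omega'[2r].
\end{equation}

We check that both maps are equivalences. Pass to graded pieces, and pull the first term back to $A'$ and $J'$, which does not change its cohomology. Then filter by the degree of forms along $q'$. We are left with maps of bounded above flat $q'^*A'$-modules, and these can be tested on the fibres at all points of $T$. At such a point
$$\LL'_x=\LL_x\oplus(W\to\delta W)\oplus Q,$$
where $Q$ is acyclic and lies in degrees $\leq-1$. The first map is a quasi-isomorphism by (a), since $\Sym(Q[-1])$ resolves the field. The second is one by (b).

As $R$ is reduced, the compatibility of traces can be checked over $R=\CC$. Then $H^0(N)=H_0(M(\CC),\CC)$ is spanned by classes of points. Apply $\rho$ to (\ref{echain}). The second map becomes the identity of cohomology with supports in $T$. The first becomes pull-back followed by the product with the fundamental class of $Z$, once the sign of $t$ is normalized. For $x\in M(\CC)$, the scheme $Z$ meets the fibre of $J'\to U$ over $x$ transversally in $q'^{-1}(x)$. So the class of $x$ goes to the class of $x$. \hfill$\Box$\\

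Any two choices of $(U,A,J)$ are dominated by a third, by Lemma \ref{lpres} and by taking fibre products of torsors.

\section{Existence of the integral}

Until \S\ref{sother}, the scheme $M$ is $(-3)$-shifted symplectic. We fix a cocycle $\omega\in F^2\widehat\Omega$ representing the symplectic form, and write $\omega_2$ for its image in $\gr^2\Omega$.

\subsection{Half-densities}

The element $\omega_2$ has degree $-1$ and weight $2$. It is odd and has level one, exactly like the differential of $\gr N$. This is where the value of the shift is used. Let $\mathcal{P}$ be the sheaf of dg-$A$-modules on $U$ given by $\gr N$, graded by level, with differential $\gr D+\omega_2$. It splits as $\mathcal{P}^0\oplus\mathcal{P}^1$ according to the parity of the weight. In the same way, $P(L,\omega_2)$ denotes $\Sigma(L)$, graded by level, with differential $\delta+\omega_2$.

\begin{prop}\label{pline}
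The module $\mathcal{P}$ is a line bundle on $M$. The parity $\epsilon$ is locally constant, and $\mathcal{P}\simeq\mathcal{P}^\epsilon$.
\end{prop}
\textbf{Proof.} A local section of $q$ gives a quasi-isomorphism from $\mathcal{P}$ to an $A$-module which is free on the monomials. By Lemma \ref{lfin} this module has generators in degrees $\leq0$, finitely many in each degree. By Nakayama's lemma it suffices to show that each closed fibre $P(L,\omega_2)$, with $L=\LL_x$, has one-dimensional cohomology, in level zero and in weight congruent to $\epsilon$.

Suppose first that $\omega_2$ is a perfect pairing on $L$ itself. Then $L$ lies in degrees $[-3,0]$. In suitable bases, with $\xi_j$ of degree $-2$ and $\eta_i$ of degree $-3$,
$$\omega_2=\sum_i dx_i\,d\eta_i+\sum_j dy_j\,d\xi_j .$$
Multiplication by $dx\,d\eta$ on $\wedge(dx)\otimes\CC[d\eta]$ has cohomology spanned by $dx$. Multiplication by $dy\,d\xi$ on $dy^{-1}\CC[dy^{-1}]\otimes\wedge(d\xi)$ has cohomology spanned by $dy^{-1}$. So the cohomology of $\omega_2$ is spanned by
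$$e=\frac{dx_1\cdots dx_a}{dy_1\cdots dy_b},$$
which has level zero and weight $a-b$. We also have $\delta e=0$. The double complex is finite in each level, so $e$ spans the cohomology of $P(L,\omega_2)$.

In general write $L=H\oplus Q$, with $H$ the cohomology and $Q$ acyclic. Then $\omega_2=\omega_H+\delta\kappa$, where $\omega_H$ is a perfect pairing on $H$. The element $\kappa$ has level zero and weight two, so it acts nilpotently in each level. Multiplication by $\exp\kappa$ identifies $P(L,\omega_2)$ with $P(H,\omega_H)\otimes\Sigma(Q)$. We conclude by the first case and by (a), (b), (c).

Finally, $\mathcal{P}^0$ and $\mathcal{P}^1$ are direct summands of a line bundle, so their ranks are locally constant. \hfill$\Box$\\

We define $K^{1/2}=\mathcal{P}$. The notation is justified as follows.

\begin{prop}\label{psq}
On $h^0(M)$ we have $(K^{1/2})^{\otimes2}\simeq\det\LL$.
\end{prop}
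\textbf{Proof.} The construction above gives a line bundle $P(L,\omega_2)$ for any complex $L$ of vector bundles on $h^0(M)$, in degrees $\leq0$, with a non-degenerate class in $H^{-1}(h^0(M),\Sym^2(L[-1]))$. As before, the class is represented on a Jouanolou torsor, and multiplication by $\exp\kappa$ compares two representatives.

This line bundle is multiplicative in direct sums. The linear form of (\ref{echain}) shows that it is invariant under termwise split injective quasi-isomorphisms. Using mapping cylinders and resolutions by vector bundles, it is thus invariant under isomorphisms in the derived category. Multiplying weight $w$ by $(\sqrt{-1})^w$ gives $P(L,\omega_2)\simeq P(L,-\omega_2)$.

Represent $\LL$ by a complex $L$ in degrees $[-3,0]$. The diagonal and the antidiagonal identify $(L,\omega_2)\oplus(L,-\omega_2)$, in the derived category, with $L\oplus L^\vee[3]$ and its hyperbolic form. That form is a perfect pairing on the complex itself. So $e$ is a generator, and
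$$P(L,\omega_2)^{\otimes2}\simeq\det\big(L^0\oplus(L^{-3})^\vee\big)\otimes\det\big(L^{-1}\oplus(L^{-2})^\vee\big)^{-1}=\det L .$$
\hfill$\Box$

\subsection{The Batalin--Vilkovisky complex}

We assume that the parity $\epsilon\in\{0,1\}$ is constant. In general one takes the direct sum over the two parts of $M$.

Let $v$ be a variable of degree $2$. For a filtered module $K$, let $\mathcal{C}^j(K)$ be the complex of homogeneous Laurent series
$$\sum_{i\gg-\infty}k_iv^i,\qquad k_i\in F^{2i+j}\widehat K,$$
with differential $D+v\omega$. Its square is zero because $\omega$ is closed and odd. The $v$-adic filtration is complete and exhaustive, with graded pieces $F^{2i+j}\widehat K$. Hence $\mathcal{C}^j$ sends equivalences to quasi-isomorphisms.

For $K=N$ all these series are finite. Indeed, in a fixed total degree the monomials which occur have level bounded below, and Lemma \ref{lfin} bounds their weights. The same lemma shows that $\mathcal{C}^j(N)$ is bounded above.

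\begin{df}
The \emph{Batalin--Vilkovisky complex} of $M$ is $\BV(M)=\mathcal{C}^\epsilon(N)[-\epsilon]$, with $u$ acting as $v^{-1}$.
\end{df}

By Lemma \ref{lrho} there is $\theta\in\widehat\Omega$ of degree $-2$ with $D\theta=\omega$, unique up to a coboundary. We have $D\circ e^{v\theta}=e^{v\theta}\circ(D+v\omega)$. So for a cocycle $\varphi$ of degree $n$ in $\BV(M)$, the coefficients of
$$e^{v\theta}\varphi=\sum_ic_i(\varphi)v^i$$
are cocycles of $N$, of degree $n-\epsilon-2i$. Each of them is a finite sum.

\begin{df}
For $M$ projective and $n\equiv\epsilon$ modulo $2$, we set
$$\int_M\varphi=\tr\,c_{(n-\epsilon)/2}(\varphi).$$
For the other values of $n$ the integral is zero.
\end{df}

\noindent\textbf{Proof of Theorem \ref{ti1}, (1)--(3).} We have
$$u\,\mathcal{C}^j(N)=\mathcal{C}^{j+2}(N),\qquad\mathcal{C}^j(N)/\mathcal{C}^{j+1}(N)\simeq\mathbb{R}\Gamma(U,\mathcal{P}^{j\bmod2})[j].$$
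The last complex is acyclic for $j=\epsilon+1$. So (1) follows from Propositions \ref{pline} and \ref{psq}.

The identity $c_i(u\varphi)=c_{i+1}(\varphi)$ gives $\int u\varphi=\int\varphi$. Additivity follows from that of cohomology with supports. For $M=S$ we can take $U=J=S$, so that $N=R$ and $\BV(M)=R[u]$. This proves (2).

All choices pull back along a map $R\to R'$. The complex $\BV(M)$ is bounded above with flat terms, and its formation commutes with $\otimes_RR'$. The maps $c_i$ and $\tr$ do so as well.

Changing $\theta$ by a coboundary multiplies $e^{v\theta}$ by a series cohomologous to $1$. If $\omega$ is replaced by $\omega+D\kappa$, with $\kappa\in F^2\widehat\Omega$, then multiplication by $e^{-v\kappa}$ identifies the two complexes. It preserves the $c_i$ if we replace $\theta$ by $\theta+\kappa$. Finally, the maps $e^{v\theta}:\mathcal{C}^j(K)\to\widehat K((v))$ are natural in $K$. So Proposition \ref{pind} shows that $K^{1/2}$, $\BV(M)$ and $\int_M$ do not depend on $(U,A,J)$. \hfill$\Box$

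\begin{cor}\label{cclass}
If $H^i(M,K^{1/2})=0$ for $i\geq n+2$, then $H^n(\BV(M))\simeq H^n(M,K^{1/2})$. This holds when $M$ is projective with fibres of dimension at most $n+1$.
\end{cor}
\textbf{Proof.} There is an exact sequence
$$H^{i+2}(\BV(M))\xrightarrow{u}H^i(\BV(M))\to H^i(M,K^{1/2})\to H^{i+3}(\BV(M)).$$
As $\BV(M)$ is bounded above, descending induction gives $H^i(\BV(M))=0$ for $i\geq n+2$. Now take $i=n$. The last claim holds because the cohomology sheaves of $K^{1/2}$ are coherent and lie in degrees $\leq0$. \hfill$\Box$

\subsection{Critical loci}\label{scrit}

Let $s$ be a section of a vector bundle $G$ of rank $b$ on $U$. Let $Y$ be its derived zero locus, so that $\OO_Y=\Sym(G^\vee[1])$, and put $K_Y=\OO_Y\otimes K_U\otimes\det G$. If $Y$ is projective, Grothendieck duality gives a trace $\mathrm{Tr}_Y:H^{a-b}(Y,K_Y)\to R$.

Let $B\in\Gamma(U,\wedge^2G^\vee)$ satisfy $\delta B=0$. This is a function of degree $-2$ on $Y$. Its critical locus $\Crit(B)$ is presented by $\Sym_{\OO_Y}(T_Y[3])$, with the differential twisted by $dB$. The Liouville form is locally $\lambda=\sum\xi_j\,dy_j+\sum\eta_i\,dx_i$. We fix the signs so that $\delta\lambda+dB=0$. The $(-3)$-shifted symplectic form is then
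$$\omega=d\lambda=D(B+\lambda).$$
The Darboux theorem \cite[Theorem 5.18]{bbj} says that every $(-3)$-shifted symplectic derived scheme over $\CC$ is Zariski locally of this form. Indeed, its Hamiltonian has degree $-2$, and so is the sum of a term linear in $\xi$ and a term quadratic in $y$.

\begin{thm}\label{tcrit}
For $M=\Crit(B)$, the line bundle $K^{1/2}$ is the pull-back of $K_Y$, and every $f\in H^n(Y,K_Y)$ lifts to $H^n(\BV(M))$. If $Y$ is projective and $n=a-b+2k$ with $k\geq0$, then for this lift
$$\int_Mf=\pm\,\mathrm{Tr}_Y\big(f\cdot B^k/k!\big).$$
\end{thm}
\textbf{Proof.} The element $e$ transforms as a generator of $K_Y$, and it is killed by every $dx_i$ and $dy_j$. So $f\mapsto fe$ is a map of complexes
$$\Gamma(J,\Omega^\bullet_{J/U}\otimes q^*K_Y)[a-b]\to F^{a-b}N,$$
whose image is killed by $\omega$ and by $\lambda$. The form $\omega$ is a perfect pairing on generators, so $e$ generates $K^{1/2}$. Write $a-b=2i+\epsilon$. The required lift is $fev^i$. With $\theta=B+\lambda$ we get $e^{v\theta}fev^i=e^{vB}fev^i$, and therefore $\int_Mf=\tr(fB^ke/k!)$.

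It remains to see that $\tr(ge)=\pm\mathrm{Tr}_Y(g)$. View the $dy_j$ as fibre coordinates on the total space of $G$, with zero section $0$. The class $1/(dy_1\cdots dy_b)$ gives the canonical map $\mathbb{R}\mathcal{H}om(\OO_0,\OO)\to\mathbb{R}\Gamma_0(\OO)$. On multiples of $dx_1\cdots dx_a$, the variables $y_j$ form the Koszul complex of the graph of $-s$, and $\rho$ is restriction to that graph. So $\rho$ turns $g\mapsto ge$ into the canonical map
$$K_Y[a-b]=\mathbb{R}\mathcal{H}om(\OO_Y,K_U[a])\to\mathbb{R}\Gamma_Y(K_U[a]),$$
which is the map defining $\mathrm{Tr}_Y$. \hfill$\Box$\\

Suppose that $R=\CC$, that $Y$ is supported at one point, and that $b=a+2k$. In a general frame of $G$, the functions $s_1,\dots,s_a$ form a system of parameters. The trace along $Y\to\{s_1=\dots=s_a=0\}$ extracts the coefficient of $y_{a+1}\cdots y_b$. In $B^k/k!$ this coefficient is $\Pf\,(B_{ij})_{i,j>a}$. Transitivity of traces gives formula (\ref{eres}). In particular, a point where $\LL$ is acyclic has weight
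$$\pm\frac{\Pf\,(B_{ij})_{i,j>a}}{\det(\partial s_i/\partial x_j)_{i,j\leq a}} .$$

\noindent\textbf{Proof of Theorem \ref{ti1}, (4).} It suffices to prove that
$$e^{v\theta}:\big(N[v^{\pm1}],D+v\omega\big)\to\big(N((v)),D\big)$$
is a quasi-isomorphism. By Proposition \ref{pind} this does not depend on the presentation. Both sides satisfy \v{C}ech descent for finite affine covers of $U$, because the terms of $N$ are sections of quasi-coherent sheaves on $J$. By the Darboux theorem we may thus assume that $M=\Crit(B)$ and $\theta=B+\lambda$.

Now $B$ is nilpotent, and every term of $\lambda$ contains some $dx_i$ or $dy_j$. So $\theta$ acts locally nilpotently on $N$, and $e^{v\theta}$ is an isomorphism onto $(N[v^{\pm1}],D)$. The inclusion of this complex in $N((v))$ is a quasi-isomorphism, since $H^*(N)$ is bounded. \hfill$\Box$

\subsection{Other shifts}\label{sother}

When the cotangent complex is shorter, no symplectic form is needed.

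\begin{prop}\label{pamp}
Let $M$ be projective, with $\LL$ of amplitude $[-2,0]$ and of rank $m$. There are a line bundle $K$ on $M$, restricting to $\det\LL$ on $h^0(M)$, and a linear map $H^m(M,K)\to R$. They commute with base change, and for $M=S$ the map is the identity.
\end{prop}
\textbf{Proof.} The fibre of $\gr N$ at $x$ is quasi-isomorphic to $\Sigma(H)$, where $H$ is the cohomology of $\LL_x$. The highest weight in $\Sigma(H)$ is $m$. It is attained only by the product of $e$ with all the $dz$, which has degree $-m$. So $\gr^wN$ is acyclic for $w>m$, and $\gr^mN\simeq\mathbb{R}\Gamma(M,K)[m]$ for a line bundle $K$. Representing $\LL$ by a three-term complex on $h^0(M)$ identifies $K$ with $\det\LL$ there. As $N$ is complete, we obtain $H^m(M,K)\simeq H^0(F^mN)$, and we compose with $\tr$. \hfill$\Box$\\

This applies to stable sheaves of positive rank and fixed determinant on any smooth projective threefold. It also applies to ideal sheaves $I$ on any smooth projective fourfold, since $\mathrm{Ext}^4(I,I)_0=0$.

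\begin{df}\label{dres}
A \emph{residue theory in shift $n$} assigns to every $n$-shifted symplectic $M$ over $S$, with $h^0(M)$ finite over $S$, a line bundle $\mathcal{L}$ on $h^0(M)$ and an $R$-linear map $\tau:\Gamma(\mathcal{L})\to R$. We require that the isomorphism class of $(\mathcal{L},\tau)$ depend only on the equivalence class of $M$, and be compatible with restriction to closed points of $S$.
\end{df}

\noindent\textbf{Proof of Theorem \ref{ti2}.} For $n=-3$ use Theorem \ref{ti1} and Corollary \ref{cclass}. For $-2\leq n\leq0$ use Proposition \ref{pamp} where $\LL$ has rank zero, and the zero map elsewhere.

Let $n\leq-4$. Let $Y_0$ be the spectrum of the free algebra with zero differential on generators of degrees $-1,-2,-2,-3$, and put $M_0=T^*[n]Y_0$. All generators of $M_0$ have negative degree. We deform it in two ways.

First let the generator of degree $-1$ have differential $\sigma$, the coordinate on $\mathbb{A}^1$. The truncation of the relative shifted cotangent bundle is the point $\sigma=0$. So $\Gamma(\mathcal{L})$ is a torsion module, and $\tau=0$. Hence $\tau$ vanishes for $M_0$.

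Next, over $\mathbb{A}^2$, give the four generators the linear differential of the Koszul complex $\OO\to\OO^2\to\OO$ of the origin. The truncation of the relative shifted cotangent bundle is now $\mathbb{A}^2$. Its fibre at the origin is $M_0$, and all other fibres are equivalent to a point. If the theory were non-zero on the point, then $\tau$ would be a section of $\mathcal{L}^{-1}$ vanishing exactly at the origin. A section of a line bundle cannot vanish only in codimension two. \hfill$\Box$\\

The argument uses only shifted cotangent bundles. So restricting to oriented or exact symplectic structures would not change the conclusion.

\section{Examples and applications}

\subsection{Sheaves on Calabi--Yau fivefolds}

Let $X\to S$ be smooth and projective, with connected fibres of dimension five and a trivialization of $\omega_{X/S}$. Consider the derived stack of stable sheaves of rank $r>0$, with fixed Hilbert polynomial and fixed determinant \cite{stv}. Its tangent complex at $E$ is $\mathbb{R}\mathrm{Hom}(E,E)_0[1]$. The $(-3)$-shifted symplectic form of \cite{ptvv} remains non-degenerate on it, because the trace splits off orthogonally.

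This stack is a $\mu_r$-gerbe over a derived scheme $M$, and the form descends to $M$. A determinant line bundle is defined on $M$ and is ample on $h^0(M)$ \cite{hl}. If there are no strictly semistable sheaves, then $h^0(M)$ is projective. Sections of high powers of this bundle lift to $M$ by Serre vanishing, so $M$ is projective too.\\

\noindent\textbf{Proof of Theorem \ref{ti0}.} Parts (1) and (2) follow from Theorem \ref{ti1} and Corollary \ref{cclass}. A spherical sheaf $E$ is a component of its fibre, and this component is equivalent to a point. Let $\tau_E$ be the integral over it, which is an isomorphism $K^{1/2}|_E\simeq\CC$. Part (3) follows from base change and additivity. \hfill$\Box$\\

\noindent\textbf{Multiplicities.} Let $E$ be an isolated point of a fibre $M_0$, with arbitrary obstructions, and let $\OO_E$ be the local ring of $h^0(M_0)$ at $E$. We define $\mu(E)$ to be the rank of the pairing
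$$\OO_E\times\Gamma(\Spec\OO_E,K^{1/2})\to\CC,\qquad(g,f)\mapsto\int gf .$$
A spherical sheaf has multiplicity one. After replacing $S$ by an \'etale neighbourhood of $0$, there is an open and closed part $M'\subset M$ which is finite over $S$ and whose fibre over $0$ is supported at $E$.

\begin{cor}\label{cmult}
For all closed points $s$ near $0$,
$$\mu(E)\leq\sum_{E'\in M'_s}\mu(E')\leq\operatorname{length}h^0(M'_s)\leq\operatorname{length}\OO_E .$$
In particular, if $\mu(E)>0$ then $E$ deforms to every nearby fibre of $X$. If $\mu(E)=\operatorname{length}\OO_E$, then $h^0(M')$ is flat over $S$ near $0$.
\end{cor}
\textbf{Proof.} Choose generators $g_i$ and $f_j$ of the finite $R$-modules $H^0(M',\OO)$ and $H^0(M',K^{1/2})$. The matrix $(\int_{M'}g_if_j)$ has entries in $R$. By base change and additivity, its rank at $s$ is $\sum\mu(E')$. Rank is lower semicontinuous and length is upper semicontinuous, which gives the inequalities. Over a reduced ring, a finite module with fibres of constant dimension is flat. \hfill$\Box$

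\subsection{Two families of examples}

\noindent\textbf{Gorenstein points.} Let $I$ be an ideal in the local ring $\OO$ of $\mathbb{A}^3$ at the origin, with $\OO/I$ Artinian and Gorenstein. By the theorem of Buchsbaum and Eisenbud \cite{be}, $I$ is generated by the signed submaximal Pfaffians $s_1,\dots,s_b$ of a skew matrix $B$ of odd size $b$. These satisfy $Bs=0$. So $\Crit(B)$ is a $(-3)$-shifted symplectic scheme with truncation $\Spec\OO/I$.

After a change of frame, $\mathfrak{a}=(s_1,s_2,s_3)$ is a parameter ideal. Put $\pi=\Pf\,(B_{ij})_{i,j>3}$. By \cite[\S5]{be} we have $(\mathfrak{a}:I)=\mathfrak{a}+(\pi)$, and hence $(\mathfrak{a}:\pi)=I$. By (\ref{eres}) and local duality, the kernel of the residue pairing on $\OO$ is $(\mathfrak{a}:\pi)$. The pairing is therefore perfect on $\OO/I$.

The proof of Corollary \ref{cmult} now shows that the length of this point is conserved in every $(-3)$-shifted symplectic deformation over a reduced base. It has three variables and $b$ equations, and $b$ can be arbitrarily large.\\

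\noindent\textbf{Shifted cotangent bundles.} Let $Y$ be a projective zero locus over $\CC$ with $a=b$, and let $M=T^*[-3]Y$. Consider the integral form on $Y$ given by
$$t=\frac{D\nu(y_1)\cdots D\nu(y_b)}{\nu(y_1)\cdots\nu(y_b)}.$$
It has weight zero, which is the highest weight on $Y$. So it is killed by all $dx_i$ and $dy_j$, and hence by $\omega$ and $\lambda$. It defines a class in $H^0(\BV(M))$ with $\int_Mt=\tr t$.

Now $t$ is the image under $\nu$ of the Thom class of $G$, and $\rho\circ\nu$ is pull-back along $-s$. So $\rho(t)$ is the localized top Chern class, and
$$\int_{T^*[-3]Y}t=\pm\deg\,[Y]^{vir}.$$
The classical virtual counts are thus special values of the integral.

\end{document}
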